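\documentclass[reqno, 11pt]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Second descents and the Legendre pencil}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that the rank has bounded exponential moments of every order in the Legendre pencil and in a class of non-isotrivial elliptic fibrations of arbitrarily large degree. These include families whose average $2$-Selmer rank is infinite.
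\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $P \in \Z[t]$ be non-zero. Twisting the Legendre pencil by $P$ gives the curves
\[
E(t): \quad P(t) y^2 = x(x - 1)(x - t).
\]
We write $\rk$ for the Mordell--Weil rank over $\Q$ and $H(t)$ for the height of $t \in \Q$. Singular fibres are omitted from all sums.

\begin{theorem}
\label{tLegendre}
Fix $\kappa > 1$. For all large $B$ the following hold.
\begin{enumerate}
\item[(i)] If $P(0)P(1) \neq 0$, then $\displaystyle \sum_{t \in \Z, \ |t| \leq B} \kappa^{\rk(E(t))} \asymp B$.
\item[(ii)] For every $P$ we have $\displaystyle \sum_{t \in \Q, \ H(t) \leq B} \kappa^{\rk(E(t))} \asymp B^2$.
\end{enumerate}
\end{theorem}

Call a non-zero $b \in \Z[t_1, \dots, t_n]$ \emph{free} if an invertible affine change of variables over $\Q$ brings it to the shape $t_1 \cdot b_0(t_2, \dots, t_n) \cdot c(t_1, \dots, t_n)^2$ for some polynomials $b_0, c$ over $\Q$.

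\begin{theorem}
\label{tIsogeny}
Let $a, b \in \Z[t_1, \dots, t_n]$ and let $E(\bt)$ be the curve $y^2 = x^3 + a(\bt) x^2 + b(\bt) x$. Assume that $b$ and $a^2 - 4b$ are free, possibly in different coordinates. Then for each fixed $\kappa > 1$ and all large $B$ we have
\[
\sum_{\bt \in \Z^n, \ \max_i |t_i| \leq B} \kappa^{\rk(E(\bt))} \asymp B^n.
\]
\end{theorem}

For instance, Theorem~\ref{tIsogeny} covers $P(t) y^2 = x^3 + x^2 + tx$ for every $P$. Here no torsion module $E(t)[\ell]$ is constant. After homogenizing, the theorem also covers every curve $y^2 = x^3 + ax^2 + bx$ over $\Q(t)$ for which $b$ and $a^2 - 4b$ each have odd valuation at exactly two places, both of degree one, with $t \in \Q$ ordered by height.

The next result shows that the $2$-Selmer groups of the Legendre pencil are far too large to give Theorem~\ref{tLegendre}.

\begin{corollary}
\label{cSha}
Let $P = 1$ and $\lambda > 0$. The integers $t$ with $\dim \mathrm{Sha}(E(t))[2] \geq \lambda \sqrt{2 \log \log |t|}$ have lower density at least $(2\pi)^{-1/2} \int_\lambda^\infty e^{-x^2/2} \, \mathrm{d}x$.
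\end{corollary}

\subsection{New ingredients}
Consider $y^2 = x^3 + ax^2 + bx$ with $b = t$. The rational points of the $2$-isogenous curve map to a group $R$ of square-free divisors of $a^2 - 4b$, and we have to bound the moments of $|R|$. A first descent places $R$ inside a Selmer group whose dimension is often of order $\sqrt{\log \log B}$. One therefore needs to show that the Cassels--Tate pairing on this group has a small kernel.

The polynomial $a^2 - 4b$ may have any degree, so its large prime factors cannot be controlled. Following Koymans--Pagano--Sofos \cite{KPS}, we discard them at a bounded cost each and pay for this with the sieve method of Erd\H{o}s \cite{Erdos}, Wolke \cite{Wolke} and Nair--Tenenbaum \cite{NT}. What remains of $R$ lies in a group $V$ that depends only on $t$ modulo a small integer. The pairing on $V$ is not periodic in $t$, however. A single large prime factor of $t$ can change all of its entries.

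We turn this sensitivity to our advantage. Suppose that $d_1, \dots, d_k \in V$ are independent and come from rational points. We show that the rough part of $t$ is then the norm of an ideal of
\[
L = \Q(\sqrt{d_1}, \dots, \sqrt{d_k}),
\]
and that Hilbert reciprocity confines this ideal to a proportion $O(|V|^{-k})$ of the ray classes. Since there are at most $|V|^k$ tuples, the size of $V$ cancels. The field $L$ has small discriminant and its ideals are counted without fractional weights. So the count comes with a power saving and can be sieved.

This proves Theorem~\ref{tIsogeny}. For the Legendre pencil we also need that the $2$-Selmer group cannot be large in several directions at once. We deduce this from the Brun--Titchmarsh inequality by adding the bad primes in increasing order.

\subsection{Previous results on ranks}
Silverman \cite{Sil85} conjectured that in an elliptic surface the rank of almost every fibre exceeds the generic rank by at most one. Even the boundedness of the average rank is open in general. It is known under the Riemann hypothesis and the Birch--Swinnerton-Dyer conjecture for the fibres, by work of Fouvry--Pomyka{\l}a \cite{FP}, Michel \cite{Michel} and Silverman \cite{Sil98}.

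Unconditional bounds for quadratic twists are due to Heath-Brown \cite{HB}, Kane \cite{Kane} and Smith \cite{SmithII}. Twists of a fixed curve with full $2$-torsion by polynomial values were treated in \cite{KPS}; see Bortolussi \cite{Bor} for random isotrivial surfaces. Koymans--Smith \cite{KS} developed a general framework in which the Selmer moments of a fixed Galois module are governed by Tamagawa ratios. Such results give bounded moments of the rank only when the Selmer moments are bounded, and this fails for $y^2 = x(x - 1)(x - t)$ with $t \in \Z$. To our knowledge, no unconditional bound for the average rank of this family was known.

For families with several parameters there are first moment bounds by Yu \cite{Yu}, Bhargava--Shankar \cite{BS} and Bhargava--Ho \cite{BH}. Their counting methods do not give all moments. Our method in turn depends on a linear factor, so it does not treat a general elliptic surface and does not prove Silverman's conjecture.

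\subsection{Previous results on descent}
Klagsbrun--Lemke Oliver \cite{KLO} showed that a rational $2$-torsion point makes the Tamagawa ratio fluctuate on the scale $\sqrt{\log \log B}$. Phillips \cite{Phillips} proved that Selmer averages are unbounded in many other torsion families.

The second descent through conics is classical, see \cite{BSD, Fisher}. The principle that it is governed by Artin symbols goes back to R\'edei \cite{Redei}. It was used statistically in twist families by Smith \cite{SmithGov} and Koymans--Smith \cite{KScubes}. Adding one prime at a time, as we do in \S\ref{sMoments}, is an idea of Swinnerton-Dyer \cite{SD} and Klagsbrun--Mazur--Rubin \cite{KMR}. The estimate of \S\ref{sMoments} concerns a fixed module and is of the type studied in \cite{KS}. We include a direct proof and claim no novelty for the statement.

\subsection{Structure of the paper}
The ray class condition is constructed in \S\ref{sRay}. In \S\ref{sSieve} we sieve it and bound the moments of $|R|$. The additional first descent for the Legendre pencil is carried out in \S\ref{sMoments}, and \S\ref{sFinal} deduces the results stated above.

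\subsection*{Notation}
\begin{itemize}
\item We write $(\cdot, \cdot)_v$ for the Hilbert symbol at a place $v$, $\Nm$ for norms and $\|\bt\| = \max_i |t_i|$. Dimensions are taken over $\mathbb{F}_2$.
\item $\PP$ and $\EE$ refer to the Haar probability measure on $\widehat{\Z}^n = \prod_p \Z_p^n$.
\item Given $F \in \Z[t_1, \dots, t_n]$, we put $\delta(q) = \PP(q \mid F(\bt))$ and $m_z(\bt) = \prod_{p \leq z} p^{v_p(F(\bt))}$. The number of primes $p > z$ dividing $F(\bt)$ is $\omega_z(\bt)$.
\item We always multiply $F$ by the product of all primes up to a large constant $p_0 \geq 2$, and we only use $z \geq p_0$.
\item Implied constants, $p_0$ and the constants $C$ may depend on the polynomials and on the order $k$ of the moment. The value of $C$ may change from line to line.
\end{itemize}

\section{Ray class majorants}
\label{sRay}
\subsection{Descent by a 2-isogeny}
Let $a, b$ lie in a field $\Bbbk$ of characteristic zero. Put $D = a^2 - 4b$, assume $bD \neq 0$ and define
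\[
E: y^2 = x^3 + ax^2 + bx, \qquad E': Y^2 = X^3 - 2aX^2 + DX.
\]
We recall some standard facts \cite[X.4]{AEC}. There are dual isogenies $\psi: E \to E'$ and $\hat{\psi}: E' \to E$ of degree $2$, and the $X$-coordinate of $\psi(x, y)$ is $x + a + b/x$. On either curve the first coordinate defines a homomorphism $\alpha$ to $\Bbbk^\ast/\Bbbk^{\ast 2}$, where $(0, 0)$ is sent to $b$ and $D$ respectively. The kernel of $\alpha$ on $E(\Bbbk)$ is $\hat{\psi}(E'(\Bbbk))$. Set
\[
R(a, b) = \alpha(E'(\Q)), \qquad R_p(a, b) = \alpha(E'(\Q_p)).
\]
For integers $a, b$, the elements of $R(a, b)$ have even valuation at all primes not dividing $D$, and
\begin{equation}
\label{eRank}
2^{\rk(E) + 2} = |\alpha(E(\Q))| \cdot |R(a, b)|, \qquad \alpha(E(\Q)) = R(-2a, D).
\end{equation}

\begin{definition}
Let $d \in \Bbbk^\ast$ and let $K = \Bbbk[\sqrt{d}]$ be the corresponding quadratic \'etale algebra, with conjugation $\gamma \mapsto \bar{\gamma}$. A \emph{$d$-solution} is an element $\gamma \in K$ such that
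\[
\Nm \gamma = b, \qquad \gamma + \bar{\gamma} + a = dw^2 \quad \text{for some } w \in \Bbbk.
\]
\end{definition}

If we put $X = dw^2$ and $\gamma = (X - a)/2 + u \sqrt{d}$, the norm condition becomes
\begin{equation}
\label{eConic}
X^2 - 2aX + D = 4du^2.
\end{equation}
Hence $(X, 2duw)$ is a point of $E'(\Bbbk)$ with image $d$ under $\alpha$. Conversely, every non-zero point with image $d$ arises in this way.

An element $\eta \in K$ of norm $1$ can be written as $\mu/\bar{\mu}$ with $\mu \in K^\ast$. The rule
\[
\partial \eta := \Nm \mu \in \Bbbk^\ast/\Bbbk^{\ast 2}
\]
defines a homomorphism. Suppose that $\Bbbk = \Q_p$ and let $\mathcal{O}$ be the maximal order of $K$. Taking $\mu = 1 + \eta$ shows that $\partial$ is locally constant. For odd $p$ it also shows that $\partial \eta = 1$ whenever $\eta \in 1 + p\mathcal{O}$.

\subsection{Local symbols}
The first lemma is an explicit form of local duality.

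\begin{lemma}
\label{lDual}
Let $\gamma_1, \gamma_2$ be $d$-solutions over $\Q_p$ and let $h \in R_p(a, b)$. Then $(h, \partial(\gamma_1/\gamma_2))_p = 1$.
\end{lemma}

\begin{proof}
The pairs $(\gamma, w)$ are the $\Q_p$-points of a smooth curve, namely a twist of $E - \{O, (0, 0)\}$. Such points are never isolated, so we may move them slightly to avoid any finite set.

Put $x_1 = \gamma_1$, $x_2 = \bar{\gamma}_2$ and $s_i = w_i \sqrt{d}$. Then $\bar{x}_i = b/x_i$, $\bar{s}_i = -s_i$ and $s_i^2 = x_i + a + b/x_i$. We may assume that $x_1 - x_2$ and $s_1 - s_2$ are invertible. For $\mu = (x_1 - x_2)/(s_1 - s_2)$ we find
\[
\bar{\mu} = \frac{b\mu}{x_1 x_2}, \qquad \frac{\mu}{\bar{\mu}} = \frac{\gamma_1}{\gamma_2}, \qquad \mu - \bar{\mu} = s_1 + s_2.
\]
Thus $\partial(\gamma_1/\gamma_2)$ is represented by $\xi = \Nm \mu = b\mu^2/(x_1 x_2)$.

The line through the points $(x_i, s_i x_i)$ of $E$ is $y = (s_1 + x_2/\mu) x - x_1 x_2/\mu$. Its third intersection with $E$ has $x = x_1 x_2/\mu^2 = b/\xi$ and $y/x = r$, where $r = s_1 + x_2/\mu - \mu$. It follows that
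\[
r^2 = \xi + a + b/\xi.
\]
Moreover, $r - \bar{r} = 2s_1 - (x_1 - x_2)/\mu - (\mu - \bar{\mu}) = 0$, so $r \in \Q_p$.

We may assume that $h$ is not a square. Choose an $h$-solution $\gamma$ with $w \neq 0$. In the field $\Q_p(\sqrt{h})$ we have
\[
\Nm(\xi - \gamma) = \xi^2 - \xi(hw^2 - a) + b = \xi \cdot \Nm(r - w\sqrt{h}).
\]
The last norm is non-zero. Therefore $\xi$ is a norm from $\Q_p(\sqrt{h})$.
\end{proof}

\begin{lemma}
\label{lConstant}
Let $p$ be odd, let $a, b, a^\ast, b^\ast \in \Z_p$ and assume that $(a^\ast, b^\ast) \equiv (a, b)$ modulo $p^{v_p(bD) + 1}$. Then $R_p(a, b) = R_p(a^\ast, b^\ast)$. Furthermore, let $\gamma$ and $\gamma^\ast$ be $d$-solutions for $(a, b)$ and $(a^\ast, b^\ast)$, and let $\lambda \in 1 + p\mathcal{O}$ have norm $b^\ast/b$. Then
\[
\Big(h, \partial \frac{\gamma^\ast}{\gamma \lambda}\Big)_p = 1 \quad \text{ for all } h \in R_p(a, b).
\]
\end{lemma}

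\begin{proof}
Suppose that $(a, b)$ has a $d$-solution $\gamma$, and put $X = \gamma + \bar{\gamma} + a$. We claim that there are $d$-solutions $\gamma_0$ for $(a, b)$ and $\gamma_0^\ast$ for $(a^\ast, b^\ast)$ with $\gamma_0^\ast/\gamma_0 \in 1 + p\mathcal{O}$.

If $v_p(X) \leq v_p(D)$, let $\rho$ be the square root of $b^\ast/b$ that is $1$ modulo $p^{v_p(D) + 1}$. Take $\gamma_0 = \gamma$ and $\gamma_0^\ast = \rho \gamma$. Then $\gamma_0^\ast + \bar{\gamma}_0^\ast + a^\ast = \rho X + a^\ast - \rho a$ lies in $X(1 + p\Z_p)$, as required.

If $v_p(X) > v_p(D)$, then \eqref{eConic} shows that $D \in d\Q_p^{\ast 2}$. Let $\sigma$ be the square root of $D^\ast/D$ that is $1$ modulo $p^{v_p(b) + 1}$. Take $\gamma_0 = (-a + \sqrt{D})/2$ and $\gamma_0^\ast = (-a^\ast + \sigma \sqrt{D})/2$. These are $d$-solutions with $w = 0$, and $\gamma_0^\ast/\gamma_0 - 1 = (\gamma_0^\ast - \gamma_0)\bar{\gamma}_0/b \in p\mathcal{O}$.

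This proves the claim. By symmetry it gives $R_p(a, b) = R_p(a^\ast, b^\ast)$. Finally, write
\[
\frac{\gamma^\ast}{\gamma \lambda} = \frac{\gamma^\ast}{\gamma_0^\ast} \cdot \frac{\gamma_0}{\gamma} \cdot \frac{\gamma_0^\ast}{\gamma_0 \lambda}.
\]
Lemma~\ref{lDual} applies to the first two factors, and the third has norm $1$ and lies in $1 + p\mathcal{O}$.
\end{proof}

\subsection{A majorant for the second descent}
\label{ssMajorant}
We make the following definition for an arbitrary non-zero polynomial $F$.

\begin{definition}
A \emph{$z$-cell of level $m$} is a non-empty set of the form
\[
\mathcal{C} = \{\bt \in \widehat{\Z}^n : \bt \equiv \bt_0 \bmod m^2, \ m_z(\bt) = m\}.
\]
\end{definition}

The residue class of $\bt$ modulo $m^2$ determines $v_p(F(\bt))$ for $p \mid m$. So $\mathcal{C}$ is cut out of this class by the conditions $p \nmid F(\bt)$ for $p \leq z$, $p \nmid m$, and
\begin{equation}
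\label{eCell}
\PP(\mathcal{C}) = m^{-2n} \prod_{p \leq z, \ p \nmid m} (1 - \delta(p)).
\end{equation}
Distinct $z$-cells are disjoint, and $m$ is divisible by all primes up to $p_0$.

Now let $a, b, b_0, c$ be integer polynomials with $b = t_1 b_0(\bt') c(\bt)^2$, where $\bt' = (t_2, \dots, t_n)$. Let $F$ be $bD$ times the product of the primes up to $p_0$. For $\bt \in \Z^n$ with $F(\bt) \neq 0$ we abbreviate $R(\bt) = R(a(\bt), b(\bt))$, and likewise $R_p(\bt)$.

Consider the points $Q \in E'(\Q)$ such that $\alpha(Q)$ is a square at $2$ and $\infty$, and such that $Q \in 2E'(\Q_q)$ for all primes $q > z$ dividing $F(\bt)$. They form a subgroup, whose image under $\alpha$ we call $R^z(\bt)$. Since $|E'(\Q_q)/2E'(\Q_q)| \leq 4$ for odd $q$, we have
\begin{equation}
\label{eIndex}
|R(\bt)| \leq 16 \cdot 4^{\omega_z(\bt)} |R^z(\bt)|.
\end{equation}

Fix a $z$-cell $\mathcal{C}$ of level $m$. Let $V \subseteq \Q^\ast/\Q^{\ast 2}$ be the group of positive square-free $d \mid m$ with $d \equiv 1 \bmod 8$ and $d \in R_p(\bt)$ for all odd $p \mid m$. By Lemma~\ref{lConstant}, this group is the same for all integer points $\bt \in \mathcal{C}$. It contains $R^z(\bt)$.

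The part $m_1$ of $t_1$ composed of primes up to $z$ is also constant on $\mathcal{C}$, and $m_1 \mid m$. Put $f = m^2/m_1$. Once the sign of $t_1$ is fixed, $|t_1|/m_1$ lies in a fixed invertible class modulo $f$.

Let $d_1, \dots, d_k \in V$ be independent. Put $K_i = \Q(\sqrt{d_i})$ and $L = K_1 \cdots K_k$. Denote the narrow ray class group of $L$ modulo $f$ by $\Cl_f$.

\begin{theorem}
\label{tMajorant}
Fix $W \geq 0$, $\bt' \in \Z^{n - 1}$ and a sign. Call an integer $t_1$ of this sign admissible if $\bt = (t_1, \bt')$ satisfies
\[
\bt \in \mathcal{C}, \quad F(\bt) \neq 0, \quad \omega_z(\bt) \leq W, \quad d_1, \dots, d_k \in R^z(\bt).
\]
There is a set $\mathcal{G} \subseteq \Cl_f$ with
\begin{equation}
\label{eG}
|\mathcal{G}| \leq 2^{k(k + W + 1)} \frac{|\Cl_f|}{\varphi(f) |V|^k}
\end{equation}
such that for each admissible $t_1$ the number $|t_1|/m_1$ is the norm of an integral ideal with class in $\mathcal{G}$.
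\end{theorem}

\begin{proof}
We may assume that an admissible $t_1$ exists. Write $b_0$ for $b_0(\bt')$. Let $V'$ consist of the $h \in V$ that are squares modulo each prime $q > z$ dividing $b_0$. Then $[V : V'] \leq 2^W$ and $d_i \in V'$.

\emph{Step 1: the ideal.} Let $t_1$ be admissible. Choose points $Q_i$ as in the definition of $R^z(\bt)$ with $\alpha(Q_i) = d_i$. Let $\gamma_i \in K_i$ be the corresponding $d_i$-solutions.

Take a prime $q > z$ dividing $F(\bt)$. Since $Q_i \in 2E'(\Q_q)$, every $d_i$ is a square in $\Q_q$, so $q$ splits completely in $L$. The two images of $\gamma_i$ in $\Q_q$ are the $x$-coordinates of the two points of $\psi^{-1}(Q_i)$. As $2 = \psi \hat{\psi}$, one of these points lies in $\hat{\psi}(E'(\Q_q))$ and has a square $x$-coordinate. We can therefore write $q = \fq_i \bar{\fq}_i$ in $K_i$ with $v_{\bar{\fq}_i}(\gamma_i)$ even, and then $v_{\fq_i}(\gamma_i) \equiv v_q(b) \bmod 2$. The $d_i$ are independent, so some prime $\mathfrak{Q}$ of $L$ lies above all of $\fq_1, \dots, \fq_k$. Define
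\[
\fa = \prod_{q > z, \ q \mid t_1} \mathfrak{Q}^{v_q(t_1)}.
\]
Its norm is $|t_1|/m_1$. If $q \nmid m b_0$ splits in $K_i$ and $\fq$ is a prime above it, then
\begin{equation}
\label{eParity}
v_\fq(\gamma_i) \equiv v_\fq(\Nm_{L/K_i} \fa) \bmod 2.
\end{equation}
For $q \mid F(\bt)$ this holds by construction. For $q \nmid F(\bt)$ the two valuations of $\gamma_i$ are $e$ and $-e$ for some $e \geq 0$. If $e > 0$, then $\gamma_i + \bar{\gamma}_i + a = d_i w^2$ has valuation $-e$, so $e$ is even.

Let $\mathcal{G}$ be the set of classes of the ideals $\fa$ as $t_1$ runs over the admissible integers.

\emph{Step 2: reciprocity.} Let $\sigma_j \in \mathrm{Gal}(L/\Q)$ change the sign of $\sqrt{d_j}$ and fix the other $\sqrt{d_i}$. For fractional ideals $\fb_1, \dots, \fb_k$ of $L$ prime to $m$, put $\mathfrak{e} = \prod_j \fb_j/\sigma_j(\fb_j)$. We claim that
\begin{equation}
\label{eClaim}
\mathcal{G} \cap \mathcal{G}\mathfrak{e} \neq \varnothing \quad \Longrightarrow \quad \Big(\frac{h}{\Nm \fb_i}\Big) = 1 \ \text{ for all } h \in V' \text{ and all } i.
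\end{equation}
Indeed, suppose that $t_1, t_1^\ast$ are admissible and that $\fa^\ast = \fa \mathfrak{e} (\lambda)$, where $\lambda$ is totally positive and $\lambda \equiv 1 \bmod f$. Since $\Nm \mathfrak{e} = 1$, we have $\Nm \lambda = t_1^\ast/t_1$. The number $\rho = c(\bt^\ast)/c(\bt)$ is $1$ modulo every $p \mid m$. Hence $\lambda_i = \rho \cdot \Nm_{L/K_i} \lambda$ is $1$ modulo every $p \mid m$ and has norm $b(\bt^\ast)/b(\bt)$. Thus
\[
\eta = \frac{\gamma_i^\ast}{\gamma_i \lambda_i} \in K_i
\]
has norm $1$.

Let $h \in V'$. The symbol $(h, \partial \eta)_v$ is trivial at $2$, at $\infty$ and at the primes $q > z$ dividing $b_0$, because $h$ is a square there. It is trivial at odd $p \mid m$ by Lemma~\ref{lConstant}. At any other prime $q$ we assert that
\begin{equation}
\label{eValuation}
v_q(\partial \eta) \equiv v_q(\rho \cdot \Nm \fb_i) \bmod 2.
\end{equation}
If $q$ is inert in $K_i$, then $v_q(\partial \eta)$ and $v_q(\Nm \fb_i)$ are even. Also $v_q(\rho) = 0$, since the primes outside $m$ that divide $c(\bt) c(\bt^\ast)$ split in $L$. If $q = \fq \bar{\fq}$ splits, write $\eta = \mu/\bar{\mu}$ and $\mathfrak{c} = \Nm_{L/K_i} \fb_i$, so that $\Nm_{L/K_i} \mathfrak{e} = \mathfrak{c}/\bar{\mathfrak{c}}$. Then \eqref{eParity} gives
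\[
v_q(\Nm \mu) \equiv v_\fq(\eta) \equiv v_\fq(\mathfrak{c}/\bar{\mathfrak{c}}) + v_q(\rho) \equiv v_q(\Nm \fb_i) + v_q(\rho) \bmod 2.
\]
This proves \eqref{eValuation}. Hilbert reciprocity now yields
\[
1 = \prod_v (h, \partial \eta)_v = \Big(\frac{h}{\Nm \fb_i}\Big) \prod_{q \nmid m} (h, \rho)_q.
\]
The last product is $1$, again by reciprocity, because $(h, \rho)_v = 1$ for $v \mid m\infty$. This proves \eqref{eClaim}.

\emph{Step 3: disjoint translates.} By Dirichlet's theorem, each character of $V'/\langle d_1, \dots, d_k \rangle$ has the form $h \mapsto (h/q)$ for a prime $q \nmid m$. This prime splits completely in $L$, so it is the norm of an ideal. Choose one such ideal for each character and let each $\fb_j$ run over these ideals. We obtain $(|V'|/2^k)^k$ ideals $\mathfrak{e}$. Applying \eqref{eClaim} to their quotients shows that the translates $\mathcal{G}\mathfrak{e}$ are pairwise disjoint.

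All these translates lie in one fibre of the norm map $\Cl_f \to (\Z/f\Z)^\ast$. The image of this map contains the common kernel of the $k$ characters $(d_i/\cdot)$, again by Dirichlet's theorem. So a fibre has at most $2^k |\Cl_f|/\varphi(f)$ elements, and \eqref{eG} follows.
\end{proof}

\section{Sieving}
\label{sSieve}
\subsection{Main sieve argument}
In this subsection $F$ is any polynomial of degree $g \geq 1$. We put $Z = B^\epsilon$, where $\epsilon > 0$ is a sufficiently small constant, and we take $B$ large.

After a unimodular change of variables, $F$ has degree $g$ in $t_1$ with constant leading coefficient. Factoring $F$ as a polynomial in $t_1$ over $\overline{\Q}_p$ then gives, for $p_0$ large,
\begin{equation}
\label{eDensity}
\delta(p^i) \ll p^{-i/g} \ \text{ for all } p \text{ and } i, \qquad \delta(p) \leq g/p \leq 1/4 \ \text{ for } p > p_0.
\end{equation}

We use Selberg's sieve \cite[Theorem 4.1]{HR} in the following form. Suppose that a finite sequence of integers is to be sifted by a set of primes $p \leq z$. Let $\nu$ be multiplicative with $0 \leq \nu(p) \leq \min(1/2, C/p)$. Assume that for each square-free $q \leq z^2$ composed of sifting primes, the number of terms divisible by $q$ is $\nu(q) \mathcal{X} + O(\mathcal{E})$. Then the number of unsifted terms is
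\begin{equation}
\label{eSelberg}
\ll_C \mathcal{X} \prod_p (1 - \nu(p)) + z^3 \mathcal{E}.
\end{equation}
Applied to the values of $F$, this gives for $M \leq Z^4$ and $z \leq Z$
\begin{equation}
\label{eProgression}
\#\{\|\bt\| \leq B : \bt \equiv \bt_0 \bmod M, \ p \nmid F(\bt) \text{ for } p \leq z, \ p \nmid M\} \ll \frac{B^n}{M^n} \prod_{p \leq z, \ p \nmid M} (1 - \delta(p)).
\end{equation}
If some prime $p \leq \min(z, p_0)$ does not divide $M$, then both sides vanish. In particular, a $z$-cell $\mathcal{C}$ of level at most $Z$ contains $O(B^n \PP(\mathcal{C}))$ integer points with $\|\bt\| \leq B$.

\begin{lemma}
\label{lTail}
Fix $A \geq 1$. For all $j \geq 1$ with $z = Z^{1/j} \geq e^{2gA}$ we have
\[
\#\{\|\bt\| \leq B : F(\bt) \neq 0, \ m_z(\bt) > Z\} \ll_A e^{-Aj} B^n.
\]
\end{lemma}

\begin{proof}
Multiply the prime factors of $F(\bt)$ in increasing order, with multiplicity, until the product $m$ first exceeds $Z$. Then $m \leq Z^2$, and the largest prime factor $y$ of $m$ is at most $z$. The $\bt$ that produce a given $m$ form a union of classes modulo $m^2$, subject to $p \nmid F(\bt)$ for $p \leq y$, $p \nmid m$. So \eqref{eProgression} bounds our count by $O(B^n \PP(m_z > Z))$.

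Put $\sigma = A/\log z \leq 1/(2g)$. For $p \leq z$ we have $p^\sigma \leq e^A$, and \eqref{eDensity} gives
\[
\EE\big[p^{\sigma v_p(F)}\big] \leq 1 + \sigma \log p \sum_{i \geq 1} \delta(p^i) p^{i\sigma} = 1 + O_A\Big(\frac{\sigma \log p}{p}\Big).
\]
Here we used $\delta(p^i) \ll 1/p$ for $i \leq 2g$ and $\delta(p^i) \ll p^{-i/g}$ otherwise. Hence $\EE[m_z^\sigma] \ll_A 1$, and $\PP(m_z > Z) \ll_A Z^{-\sigma} = e^{-Aj}$.
\end{proof}

\begin{theorem}
\label{tSieve}
Let $\Phi$ be defined on the integer points with $F(\bt) \neq 0$, and let $C > 1$. Assume that $0 \leq \Phi(\bt) \leq C^{\omega(F(\bt))}$. Assume also that for all large $B$ and all integers $j \geq 1$ with $z = Z^{1/j} \geq p_0$ we have
\begin{equation}
\label{eHyp}
\sum_{\|\bt\| \leq B, \ m_z(\bt) \leq Z} \Phi(\bt)^2 \leq C^j B^n.
\end{equation}
Then $\sum_{\|\bt\| \leq B} \Phi(\bt) \ll B^n$.
\end{theorem}

\begin{proof}
Choose $A$ with $e^A \geq \max(4C, p_0)$ and put $J = \lfloor (\log Z)/(2gA) \rfloor$. Attach to $\bt$ the least $j \leq J$ such that $m_{Z^{1/j}}(\bt) \leq Z$, if there is one. By Lemma~\ref{lTail}, a given $j$ occurs for $O(e^{-A(j - 1)} B^n)$ points. By \eqref{eHyp} and Cauchy--Schwarz these points contribute $O(2^{-j} B^n)$, which is summable over $j$.

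There are $O(e^{-AJ} B^n) = O(Z^{-1/(2g)} B^n)$ points with no such $j$. They are negligible because $\Phi(\bt) \leq B^{o(1)}$.
\end{proof}

\subsection{Sieving the ideals}
For a number field $L$ of degree $2^k$, let $\varrho_L$ be the residue of $\zeta_L$ at $1$ and put $\vartheta_p = \prod_{\mathfrak{p} \mid p} (1 - 1/\Nm \mathfrak{p})$. There are $C, \theta > 0$, depending only on $k$, such that for every integer $f \geq 1$ each narrow ray class modulo $f$ contains
\begin{equation}
\label{eIdeals}
\frac{\varrho_L Y}{|\Cl_f|} \prod_{p \mid f} \vartheta_p + O_k\big((f \cdot |\mathrm{disc}\, L|)^C Y^{1 - \theta}\big)
\end{equation}
integral ideals of norm at most $Y$. This is the standard consequence of Perron's formula and the convexity bound \cite{Rademacher} for the Hecke $L$-functions of modulus $f\infty$. We also use the Minkowski bound $|\Cl_f| \ll_k (f \cdot |\mathrm{disc}\, L|)^C$.

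\begin{theorem}
\label{tMain}
Let $a, b \in \Z[t_1, \dots, t_n]$ with $b$ free and $a^2 \neq 4b$. Then for every $k \geq 1$ we have
\[
\sum_{\|\bt\| \leq B} |R(a(\bt), b(\bt))|^k \ll B^n.
\]
\end{theorem}

\begin{proof}
Scale the coordinates in the definition of freeness so that integer points map to integer points. The box then maps injectively into a box of size $O(B)$. Replacing $(a, b)$ by $(\lambda^2 a, \lambda^4 b)$ for a suitable integer $\lambda$ does not change $R$. So we may assume that we are in the situation of \S\ref{ssMajorant}. We take $p_0 \geq 2^{k + 2}$.

We have $|R(\bt)| \leq 2^{\omega(F(\bt)) + 1}$. By Theorem~\ref{tSieve} it is enough to prove, for each $k$, that
\begin{equation}
\label{eGoal}
\sum_{\|\bt\| \leq B, \ m_z(\bt) \leq Z} |R(\bt)|^k \ll C^j B^n, \qquad z = Z^{1/j} \geq p_0.
\end{equation}
Throughout the box we have $\omega_z(\bt) \leq W$ for some $W \ll \log B/\log z \ll j$.

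Fix a $z$-cell $\mathcal{C}$ of level $m \leq Z$, independent elements $d_1, \dots, d_k \in V$ and a sign $\pm$. Note that $f$ and $\mathrm{disc}\, L$ are at most $Z^C$. Let $\mathcal{N}$ count the $\bt \in \mathcal{C}$ in the box for which $t_1$ has the given sign and $d_1, \dots, d_k \in R^z(\bt)$.

Let $G$ be the largest integer that exceeds neither $|\Cl_f|$ nor the right side of \eqref{eG}. For each $\bt'$ enlarge the set of Theorem~\ref{tMajorant} to a set $\mathcal{G}(\bt')$ of exactly $G$ classes. Consider the pairs $(\bt', \fa)$ such that $\|\bt'\| \leq B$, the vector $\bt'$ lies in the class modulo $m^2$ prescribed by $\mathcal{C}$, and $\fa$ is an integral ideal of norm at most $B/m_1$ with class in $\mathcal{G}(\bt')$. Attach to each pair the integer $F(\pm m_1 \Nm \fa, \bt')$. By Theorem~\ref{tMajorant}, $\mathcal{N}$ is at most the number of pairs for which this integer has no prime factor $p \leq z$ with $p \nmid m$.

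Let $q \leq z^2$ be square-free and coprime to $m$. Since $L$ is unramified at $q$, the norm map $(\mathcal{O}_L/q)^\ast \to (\Z/q\Z)^\ast$ is onto. By the Chinese remainder theorem, so is $\Cl_{fq} \to \Cl_f \times (\Z/q\Z)^\ast$. Hence \eqref{eIdeals} shows that, for each $\bt'$ and each unit $u$ modulo $q$, the number of $\fa$ in our set with $\Nm \fa \equiv u \bmod q$ is
\[
\frac{G \varrho_L B}{|\Cl_f| m_1 \varphi(q)} \prod_{p \mid mq} \vartheta_p + O(Z^C B^{1 - \theta}).
\]
The main term does not depend on $\bt'$ or $u$. Recall that $t_1 \mid F$. Summing over $\bt'$ and $u$, we find that the attached integer is coprime to $q$ for
\[
\mathcal{X} \prod_{p \mid q} (1 - \nu(p)) + O(Z^C B^{n - \theta})
\]
pairs, where
\[
\mathcal{X} = \Big(\frac{2B}{m^2}\Big)^{n - 1} \frac{G \varrho_L B}{|\Cl_f| m_1} \prod_{p \mid m} \vartheta_p, \qquad 1 - \nu(p) = \frac{\vartheta_p (1 - \delta(p))}{1 - 1/p}.
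\]
Since $\delta(p) \geq 1/p$, we have $0 \leq \nu(p) \leq (2^k + g)/p \leq 1/2$. By inclusion and exclusion we may apply \eqref{eSelberg}. Using \eqref{eCell}, \eqref{eG} and $m_1 \varphi(f) = m^2 \prod_{p \mid m} (1 - 1/p)$, we obtain
\begin{equation}
\label{eN}
\mathcal{N} \ll \frac{2^{kW} B^n \PP(\mathcal{C})}{|V|^k} \cdot \varrho_L \prod_{p \leq z} \frac{\vartheta_p}{1 - 1/p} + Z^C B^{n - \theta}.
\end{equation}

It remains to bound the factor involving $\varrho_L$. The class number formula for the quadratic subfields of $L$ gives $\varrho_L \gg Z^{-C}$. For small $\epsilon$, equation \eqref{eIdeals} with $f = 1$ therefore shows that $L$ has at least $\varrho_L Y/2$ ideals of norm at most $Y$ whenever $Y \geq B^{1/2}$. Consequently
\[
\varrho_L \log B \ll \sum_{\Nm \fa \leq B} \frac{1}{\Nm \fa} \leq \prod_{p \leq B} \vartheta_p^{-1}.
\]
Since $\vartheta_p \geq (1 - 1/p)^{2^k}$, Mertens' theorem gives
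\[
\varrho_L \prod_{p \leq z} \frac{\vartheta_p}{1 - 1/p} \ll \Big(\frac{\log B}{\log z}\Big)^{2^k} \ll j^{2^k}.
\]

Now sum \eqref{eN} over the two signs, over the at most $|V|^k \leq Z^k$ tuples $(d_i)$, and over the at most $Z^{2n + 1}$ cells. The cells are disjoint, and the error terms add up to $O(B^n)$ if $\epsilon$ is small. Thus the number of independent $k$-tuples in $R^z(\bt)$, summed over the range of \eqref{eGoal}, is $O(C^j B^n)$.

If $|R^z(\bt)| \geq 2^{k + 1}$, then at least half of all $k$-tuples in $R^z(\bt)$ are independent. Together with \eqref{eIndex}, this proves \eqref{eGoal}.
\end{proof}

\section{First descent moments}
\label{sMoments}
We now study the curves
\[
E(\bt): \quad y^2 = (x - e_1)(x - e_2)(x - e_3), \qquad (e_1, e_2, e_3) = (0, Pu_1, Pu_2),
\]
where $P$ is a non-zero integer polynomial with no repeated non-constant factor. There are two cases.
\begin{enumerate}
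\item[(A)] $n = 1$, $(u_1, u_2) = (1, t)$ and $P(0)P(1) \neq 0$. We put $I = \{1, 2\}$.
\item[(B)] $n = 2$ and $(u_1, u_2) = (t_1, t_2)$. We put $I = \{1, 2, 3\}$.
\end{enumerate}
The letters $i, i', i''$ will denote a permutation of $1, 2, 3$. For $i \in I$ the polynomial $\ell_i = (e_{i'} - e_{i''})/P$ is linear.

The Kummer map $(x, y) \mapsto (x - e_1, x - e_2, x - e_3)$ takes values in the group of triples $(d_1, d_2, d_3)$ of square classes with product $1$. Let $\pi_i$ be the projection to $d_i$. We also write $\pi_i$ for its composite with the Kummer map.

\begin{theorem}
\label{tFirst}
For every $k \geq 1$ we have $\sum_{\|\bt\| \leq B} \min_{i \in I} |\pi_i(E(\bt)(\Q))|^k \ll B^n$.
\end{theorem}

\subsection{Local conditions}
Let $F$ be the product of the distinct primitive irreducible factors of $u_1 u_2 (u_1 - u_2) P$, multiplied by the primes up to $p_0$. We take $p_0$ larger than the content of $P$. As $F$ has no repeated non-constant factor, its singular locus has codimension at least $2$, and Hensel's lemma gives $\delta(p^2) \ll p^{-2}$.

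Call a prime $p \mid F(\bt)$ \emph{simple} if $p > p_0$ and $p^2 \nmid F(\bt)$, and \emph{bad} otherwise. At a simple prime let $\mathcal{L}_p$ be the local Kummer image. It has order $4$, and there are two possibilities.

We say that $p$ has \emph{type $i$} if $p \nmid P(\bt)$ and $v_p(e_{i'} - e_{i''}) = 1$. The other two differences are then units, and
\begin{equation}
\label{eType}
\mathcal{L}_p = \big\{(d_1, d_2, d_3) : d_i = (e_{i'} - e_i)^{v_p(d_{i'})}\big\}.
\end{equation}
Indeed, if $x \not\equiv e_{i'} \bmod p$, then $d_{i'} = d_{i''}$ is unramified and $d_i = 1$. If $x \equiv e_{i'} \bmod p$, then $d_i = e_{i'} - e_i$, and $d_{i'}$, $d_{i''}$ both have odd valuation. This proves one inclusion, and both sides have order $4$.

We say that $p$ is \emph{additive} if $v_p(P(\bt)) = 1$. At least two of the differences then have valuation $1$, and the third has valuation $1$ or $2$. The image of $(e_i, 0)$ has coordinates $e_i - e_{i'}$ and $e_i - e_{i''}$ at $i'$ and $i''$, so it is ramified for each $i$. Thus $\mathcal{L}_p$ is the image of the $2$-torsion, and its only unramified element is trivial.

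In both cases $\mathcal{L}_p$ depends only on $\bt$ modulo $p^2$. By local duality \cite{PR}, it is isotropic for the pairing
\[
\langle d, d^\ast \rangle_p = (d_1, d_2^\ast)_p (d_2, d_1^\ast)_p.
\]
The group of unramified triples is also isotropic at odd primes.

For $\bt \in \widehat{\Z}^n$ and $z \geq p_0$, let $S_z$ be the group of rational triples that are
\begin{itemize}
\item trivial at $\infty$ and at all bad primes $p \leq z$,
\item in $\mathcal{L}_p$ at all simple primes $p \leq z$,
\item unramified at all other primes.
\end{itemize}
Put $\Delta_z = \min_{i \in I} \dim \pi_i(S_z)$, and let $\beta_z$ be the number of bad primes up to $z$. Both are constant on $z$-cells.

For an integer point $\bt$, consider the elements of the global Kummer image that are trivial at $\infty$, at the bad primes up to $z$, and at the primes above $z$ dividing $F(\bt)$. They lie in $S_z$. Therefore
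\begin{equation}
\label{eTruncate}
\min_{i \in I} \dim \pi_i(E(\bt)(\Q)) \leq \Delta_z + O(1 + \beta_z + \omega_z(\bt)).
\end{equation}

\subsection{Adding primes}
Call a prime $p \in (z, 2z]$ \emph{generic} if $\pi_i(S_z)$ contains a non-square modulo $p$ for each $i \in I$.

\begin{lemma}
\label{lStep}
Suppose that exactly one prime $p \in (z, 2z]$ divides $F(\bt)$, and that it is simple and generic. Then $\dim \pi_i(S_{2z}) \leq \dim \pi_i(S_z)$ for all $i \in I$. The inequality is strict if $p \mid \ell_i(\bt)$.
\end{lemma}

\begin{proof}
The groups $S_z$ and $S_{2z}$ satisfy the same isotropic conditions away from $p$. Hilbert reciprocity gives $\langle d, d^\ast \rangle_p = 1$ for $d \in S_z$ and $d^\ast \in S_{2z}$. If $d^\ast$ is ramified at $p$, then exactly one coordinate $d_i^\ast$ is unramified, and $\langle d, d^\ast \rangle_p = (d_i/p)$. Since $p$ is generic, this index $i$ does not belong to $I$.

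Suppose first that we are in case (B), or that $p$ has type $i$ for some $i \in I$. In the latter situation $d_i^\ast$ is always unramified by \eqref{eType}. In either situation no element of $S_{2z}$ is ramified at $p$, so $S_{2z} \subseteq S_z$. If $p \mid \ell_i(\bt)$, then $p$ has type $i$ or is additive. The $i$-th coordinate of every unramified element of $\mathcal{L}_p$ is then a square, so $\pi_i(S_{2z}) \neq \pi_i(S_z)$.

What remains is an additive prime in case (A). Such a prime divides no $\ell_i(\bt)$, because $P(0)P(1) \neq 0$ and $p$ is simple. All ramified elements of $S_{2z}$ have valuations $(1, 1, 0)$ modulo $2$. So the unramified elements form a subgroup $S$ of index at most $2$. It lies in $S_z$ and is trivial at $p$. Hence $\dim \pi_i(S_{2z}) \leq \dim \pi_i(S) + 1 \leq \dim \pi_i(S_z)$.
\end{proof}

Let $J_z$ be the least number of factors that must be removed from the product of the simple primes up to $z$ to leave a product $m' \leq z^{1/2}$.

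\begin{lemma}
\label{lGeneric}
The sum of $1/p$ over the non-generic primes $p \in (z, 2z]$ is $O(2^{J_z - \Delta_z}/\log z)$. Moreover, $\EE[2^{kJ_z}] \ll 1$ for every $k$.
\end{lemma}

\begin{proof}
Let $i \in I$. The elements of $\pi_i(S_z)$ are positive products of simple primes up to $z$, and they are $1$ modulo $8$. Those dividing $m'$ form a subgroup of dimension at least $\Delta_z - J_z$ and define distinct characters modulo $m'$. If all of them are squares modulo $p$, then $p$ lies in a subgroup of $(\Z/m'\Z)^\ast$ of index at least $2^{\Delta_z - J_z}$. The first claim now follows from the Brun--Titchmarsh inequality.

For $j \geq 1$ let $M_j$ be the product of the simple primes up to $z^{1/j}$, and let $N_j$ count the simple primes in $(z^{1/j}, z]$. By independence and Mertens' estimates we have $\EE[M_j^{j/\log z}] \ll 1$ and $\EE[4^{kN_j}] \ll j^C$. The first bound gives $\PP(M_j > z^{1/2}) \ll e^{-j/2}$. If $j$ is the largest index with $M_j > z^{1/2}$, then $J_z \leq N_{j + 1}$. If there is no such index, then $J_z = 0$. Cauchy--Schwarz now gives
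\[
\EE[2^{kJ_z}] \ll 1 + \sum_{j \geq 1} e^{-j/4} (j + 1)^C \ll 1. \qedhere
\]
\end{proof}

\begin{lemma}
\label{lDrift}
For every $k \geq 1$ we have $\EE[2^{k\Delta_z}] \ll 1$, uniformly in $z \geq p_0$.
\end{lemma}

\begin{proof}
Condition on the components of $\bt$ at the primes up to $z$. Let $N$ be the number of primes in $(z, 2z]$ dividing $F(\bt)$. The elements of $S_{2z}$ that are trivial at these primes lie in $S_z$, so $\Delta_{2z} \leq \Delta_z + 4N$. We estimate the conditional expectation of $2^{k(\Delta_{2z} - \Delta_z)} - 1$.

The event $N = 0$ contributes nothing. The event that $N \geq 2$ or that one of the new primes is bad contributes $O((\log z)^{-2})$. A single non-generic simple prime contributes $O(\min(1, 2^{J_z - \Delta_z})/\log z)$ by Lemma~\ref{lGeneric}. A single generic simple prime contributes at most $0$ by Lemma~\ref{lStep}.

Now let $i \in I$ attain the minimum defining $\Delta_z$, and let $p$ be generic. With probability $(1 + o(1))/p$, the prime $p$ is the only new prime, is simple and divides $\ell_i(\bt)$. On this event $\Delta_{2z} \leq \Delta_z - 1$. Since $\sum_{z < p \leq 2z} 1/p \sim (\log 2)/\log z$, the conditional expectation is at most
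\[
\frac{1}{\log z} \Big(-\frac{\log 2}{2} + o(1) + O\big(\min(1, 2^{J_z - \Delta_z})\big)\Big).
\]
For $z \geq z_0$ and $\Delta_z \geq J_z + C$, this is at most $-1/(4 \log z)$. If $\Delta_z < J_z + C$, it is $O(1/\log z)$ and $2^{k\Delta_z} \ll 2^{kJ_z}$. Taking expectations and using Lemma~\ref{lGeneric}, we get
\[
\EE[2^{k\Delta_{2z}}] \leq \Big(1 - \frac{1}{4 \log z}\Big) \EE[2^{k\Delta_z}] + \frac{C}{\log z} \qquad (z \geq z_0).
\]
As $\Delta_z$ is bounded for $z \leq 2z_0$, the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tFirst}]
Let $\Phi(\bt)$ be the summand, so that $\Phi(\bt) \leq 2^{k(\omega(F(\bt)) + 1)}$. Let $z = Z^{1/j}$ and recall that $\omega_z(\bt) \ll j$. We split the sum in \eqref{eHyp} into cells and apply \eqref{eProgression} and \eqref{eTruncate}. This bounds it by
\[
\ll C^j B^n \, \EE[4^{k\Delta_z} C^{\beta_z}].
\]
We have $\EE[C^{2\beta_z}] \ll 1$ because $\delta(p^2) \ll p^{-2}$. So the expectation is bounded by Cauchy--Schwarz and Lemma~\ref{lDrift}. Theorem~\ref{tSieve} completes the proof.
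\end{proof}

\section{Proof of main theorems}
\label{sFinal}
The lower bounds in Theorems~\ref{tLegendre} and~\ref{tIsogeny} hold because the rank is non-negative. For the upper bounds we may take $\kappa = 2^k$ with $k \in \Z_{\geq 1}$.

\subsection{Proof of Theorem \ref{tIsogeny}}
By \eqref{eRank} we have
\[
2^{\rk(E(\bt))} \leq |R(a(\bt), b(\bt))| \cdot |R(-2a(\bt), D(\bt))|.
\]
Both $b$ and $D$ are free, so Theorem~\ref{tMain} bounds all moments of each factor. The result follows from Cauchy--Schwarz. \qed

\subsection{Proof of Theorem \ref{tLegendre}}
Removing a square factor from the twisting polynomial does not change the smooth fibres. So in part (i) we are in case (A) of \S\ref{sMoments}.

In part (ii) write $t = t_2/t_1$ in lowest terms with $t_1 > 0$. Then $E(t)$ is the twist of $y^2 = x(x - t_1)(x - t_2)$ by $t_1 P(t_2/t_1)$. Up to an even power of $t_1$ this is an integer polynomial in $t_1, t_2$. Extending the sum to all pairs $(t_1, t_2)$ puts us in case (B).

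For $i \in I$, move the point $(e_i, 0)$ to the origin. The curve becomes $y^2 = x^3 + a_i x^2 + b_i x$ with $b_i = (e_i - e_{i'})(e_i - e_{i''})$, and $\alpha$ becomes $\pi_i$. Explicitly,
\[
b_1 = u_1 u_2 P^2, \qquad b_2 = u_1 (u_1 - u_2) P^2, \qquad b_3 = u_2 (u_2 - u_1) P^2.
\]
In case (A) we have $b_1 = tP^2$ and $b_2 = (1 - t)P^2$. In case (B) each $b_i$ is a square times two independent linear forms. Thus $b_i$ is free for all $i \in I$.

We apply \eqref{eRank} with the index $i \in I$ for which $|\pi_i(E(\bt)(\Q))|$ is smallest. This gives
\[
2^{\rk(E(\bt))} \leq \min_{i \in I} |\pi_i(E(\bt)(\Q))| \cdot \prod_{i \in I} |R(a_i(\bt), b_i(\bt))|.
\]
Every factor on the right has bounded moments of all orders, by Theorems~\ref{tFirst} and~\ref{tMain}. H\"older's inequality concludes the proof. \qed

\subsection{Proof of Corollary \ref{cSha}}
Let $s(t)$ be the number of primes whose square divides $t - 1$. Consider the positive square-free products $d$ of odd primes that divide $t - 1$ exactly once. Require $d$ to be a square at $2$, at all primes dividing $t$, and at all primes whose square divides $t - 1$.

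Formula \eqref{eType} is valid at every odd prime dividing $t - 1$ exactly once, where it reads $d_1 = 1$. Hence $(1, d, d)$ lies in the $2$-Selmer group. Counting the conditions on $d$, we obtain
\[
\dim \mathrm{Sha}(E(t))[2] = \dim \mathrm{Sel}^2(E(t)) - \rk(E(t)) - 2 \geq \omega(t - 1) - \omega(t) - \rk(E(t)) - O(1 + s(t)).
\]
By LeVeque's theorem \cite{LeVeque}, the ratio $(\omega(t - 1) - \omega(t))/\sqrt{2 \log \log |t|}$ has a standard normal limiting distribution. The function $s(t)$ has bounded average, and so does $\rk(E(t))$ by Theorem~\ref{tLegendre}. The corollary follows. \qed

\end{document}
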